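\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\ids}{\mathcal{N}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\newtheorem{ltheorem}{Theorem}
\newtheorem{lcorollary}{Corollary}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\renewcommand{\thelcorollary}{\Alph{lcorollary}}

\begin{document}

\title{Gevrey threshold for the absolute continuity of the density of states of quasi-periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
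\maketitle

\begin{abstract}
We prove that for almost every frequency the density of states of a one-frequency Schr\"odinger operator with a potential of Gevrey class $s<2$ is absolutely continuous on the set where the Lyapunov exponent is positive, while for every $s>2$ this set can carry a singular continuous component of mass arbitrarily close to one.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The number of energy levels per unit volume is the most basic statistic of a quantum particle in a homogeneous medium. Its regularity in the energy measures how strongly the levels can cluster, and it enters most arguments on localization and on the size of the spectrum.

For a quasi-periodic medium the model is the family of operators
\[
 (H_x\psi)(n)=\psi(n+1)+\psi(n-1)+V(x+n\alpha)\,\psi(n),\qquad x\in\T=\R/\Z,
\]
acting on $\ell^2(\Z)$, where $V:\T\to\R$ is continuous and $\alpha$ is irrational. If $\mu_x$ is the spectral measure of $H_x$ at the site $0$, then $\nu:=\int\mu_x\,dx$ is the \emph{density of states}, and its distribution function $\ids$ is the \emph{integrated density of states} (IDS). The exponential growth rate of the solutions of $H_x\psi=E\psi$ is the \emph{Lyapunov exponent} $L(E)$.

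Craig and Simon~\cite{CS} proved that $\ids$ is log-H\"older continuous, so $\nu$ has no atoms. Where $L$ vanishes, Kotani~\cite{Ko} showed that absolute continuity of $\nu$ amounts to absolute continuity of almost every $\mu_x$. Where $L$ is positive almost every $\mu_x$ is singular, and absolute continuity of $\nu$ can only come from the motion of the energy levels with the phase $x$.

Recall that $V$ belongs to the \emph{Gevrey class} $G^s$ if, for some $C$ and all $r\ge0$,
\[
 \norm{V^{(r)}}_\infty\le C^{r+1}(r!)^s .
\]
Thus $G^1$ consists of the analytic functions. A point is \emph{flat} for $V$ if all derivatives of positive order vanish there. Let $\tau(\alpha)$ be the infimum of the $\tau\ge1$ for which $\inf_{n\ne0}|n|^\tau\norm{n\alpha}_\T>0$. The frequency is \emph{Diophantine} if $\tau(\alpha)<\infty$, and \emph{strongly Diophantine} if
\[
 \inf_{n\neq0}\ |n|\,\log^3(1+|n|)\,\norm{n\alpha}_\T>0 .
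\]
The last condition holds for almost every $\alpha$ and implies $\tau(\alpha)=1$.

In~\cite{El}, Eliasson proved that $H_x$ has almost surely pure point spectrum when $\alpha$ is Diophantine and $V$ is a large multiple of a Gevrey function without flat points. He later asked whether at large coupling the IDS is absolutely continuous or singular continuous~\cite[Problem 4.2.1]{MY}.

For analytic potentials the answer is absolute continuity. Goldstein and Schlag obtained H\"older continuity in~\cite{GS1}, and in~\cite{GS2} absolute continuity for perturbations of trigonometric polynomials and almost every frequency. Avila and Damanik~\cite{AD} treated the non-critical almost Mathieu operator, and Ge, Jitomirskaya and Zhao~\cite{GJZ} its analytic perturbations. For a fixed Diophantine frequency, Wang, Xu, You and Zhou~\cite{WXYZ} settled the case of large trigonometric polynomials, and Li, Wang, You and Zhou~\cite{LWYZ} that of large analytic potentials. See also the recent preprint~\cite[Theorem 1.4]{Sup}.

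At the other end of the scale, Avila, Damanik and Zhang~\cite{ADZ} proved that $\nu$ is generically singular when $V$ is merely continuous. In between, Klein~\cite{Kl} obtained a modulus of continuity for the IDS of certain Gevrey potentials. As far as we know it was open whether a smooth potential with a Diophantine frequency can have singular density of states at energies with positive exponent, and how much regularity excludes this.

\subsection{Results}
For a Diophantine $\alpha$ with $\tau=\tau(\alpha)$ set
\[
 s_0(\alpha):=1+\tau\,(1+2\tau-2/\tau)^6 .
\]
Notice that $s_0(\alpha)=2$ for almost every $\alpha$.

\begin{ltheorem}\label{thmA}
Let $\alpha$ be Diophantine, $s>s_0(\alpha)$ and $\varepsilon>0$. For every large $\lambda$ there is $U_\lambda\in G^s$, with Gevrey constant independent of $\lambda$, such that for the potential $V=\lambda U_\lambda$ some compact set $\Sigma\subset\R$ of Hausdorff dimension zero satisfies
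\[
 \nu(\Sigma)>1-\varepsilon\qquad\text{and}\qquad L(E)\ge\tfrac12\log\lambda\quad\text{for all }E\in\Sigma .
\]
\end{ltheorem}

In the opposite direction, a singular part can only exist if the IDS is nearly as irregular as the theorem of Craig and Simon allows. Let $\nu_{\rm sing}$ be the singular part of $\nu$.

\begin{ltheorem}\label{thmB}
Let $\alpha$ be Diophantine and $V\in G^s$ for some $s<\infty$. There is $q=q(s,\alpha)$ such that for $\nu_{\rm sing}$-almost every $E$ with $L(E)>0$,
\[
 \nu([E-\delta,E+\delta])\ge(\log\delta^{-1})^{-q}\qquad\text{for all small }\delta>0 .
\]
\end{ltheorem}

Together the two theorems locate the threshold.

\begin{lcorollary}\label{corA}
Let $\alpha$ be strongly Diophantine. If $s<2$, then for every $V\in G^s$ the restriction of $\nu$ to $\{L>0\}$ is absolutely continuous. If $s>2$, then for some $V\in G^s$ this restriction has a non-zero singular continuous part.
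\end{lcorollary}

They also answer Eliasson's question for all the potentials of his theorem, at strongly Diophantine frequencies.

\begin{lcorollary}\label{corB}
Let $\alpha$ be strongly Diophantine and let $U\in G^s$, $s<\infty$, have no flat points. Then for all large $\lambda$ the IDS of $V=\lambda U$ is absolutely continuous.
\end{lcorollary}

\begin{remark}
In Theorem~\ref{thmA} every $E\in\Sigma$ is an eigenvalue of some $H_x$, with an exponentially decaying eigenfunction. We make no claim about $L$ outside $\Sigma$.
\end{remark}

\subsection{Relations with other thresholds}
The index $2$ is known to be critical for the continuity of the Lyapunov exponent. Wang and You~\cite{WY} constructed smooth points of discontinuity, and Ge, Wang, You and Zhao~\cite{GWYZ} placed them in $G^s$ for every $s>2$, at frequencies of bounded type. For these frequencies continuity holds when $s<2$, see~\cite{Kl,CGYZ}. Xu and Zhang~\cite{XZ} recently found Gevrey potentials whose exponent is discontinuous in the energy. These results do not determine the type of $\nu$, since an absolutely continuous measure may have a discontinuous logarithmic potential. The comparison raises the following questions.

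\begin{question}
Is $\nu$ absolutely continuous on $\{L>0\}$ when $V\in G^2$?
\end{question}

\begin{question}
Can the examples of Theorem~\ref{thmA} be chosen with $L>0$ at all energies, or with $\nu$ purely singular?
\end{question}

\subsection{Sketch of the proof and organization}
For Theorem~\ref{thmB} we write $\nu$ as the image of Lebesgue measure under the quantile function $Q(x,u)$ of $\mu_x$. Where $L>0$, Proposition~\ref{quantile} approximates $Q$ with exponential accuracy by an eigenvalue of a matrix of polynomial size. It follows that $Q$ has an approximate derivative in $x$. Where this derivative is not zero the image is absolutely continuous. Where it is zero, $Q$ is exponentially close to one of polynomially many numbers.

The passage from growth of transfer matrices to resolvent bounds follows~\cite{DT,JM}, and the Fourier truncation of $V$ follows~\cite{Kl}. Resultants were used for Dirichlet eigenvalues in~\cite{GS2}. The plan of confining $\nu_{\rm sing}$ to a thin set, which a modulus of continuity then excludes, appears in~\cite{WXYZ}, where it is carried out by duality.

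For Theorem~\ref{thmA} we prescribe the eigenvalue as a function of the phase and solve for the potential, as Craig~\cite{Cr} and P\"oschel~\cite{Po} did for almost periodic sequences. The prescribed function is a smooth staircase which maps a Cantor set $K$ of nearly full measure onto a set of dimension zero. It is even, so that as in~\cite{FSW} resonances occur only when the orbit of $x$ returns near $x$ or $-x$. We correct the potential scale by scale near $K$, in the spirit of the flat tangencies of~\cite{WY,GWYZ}, but on a set of positive measure instead of at finitely many points.

The threshold comes from the following balance. A step of width $\ell$ in a function of class $G^s$ has height at most about $\exp(-\ell^{-1/(s-1)})$. It has to dominate the tunnelling between two returns, which is about $\exp(-1/\ell)$. Both are possible when $s>2$. To lose nothing in this balance, Proposition~\ref{divisor} controls all derivatives of the small divisors.

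\paragraph{Organization:} Section~\ref{sec:basic} fixes the notation and recalls known results. Sections~\ref{sec:finite} and~\ref{sec:phase} study the finite scale quantiles, and Section~\ref{sec:upper} bounds $\nu$ by large deviations. The staircase is built in Section~\ref{sec:stair} and the potential in Section~\ref{sec:correct}. The results are proved in Section~\ref{sec:proofs}. Two appendices contain the auxiliary lemmas.

\paragraph{Logical structure:} Theorem~\ref{thmA} depends on Sections~\ref{sec:stair}, \ref{sec:correct} and Appendix~\ref{app:tri}. Theorem~\ref{thmB} depends on Sections~\ref{sec:finite}, \ref{sec:phase} and Appendix~\ref{app:sard}. Klein's theorem and Section~\ref{sec:upper} are used only for the corollaries.

\section{Basic definitions and general facts}\label{sec:basic}

\subsection{Notation}
\begin{itemize}
\item We write $|X|$ for the Lebesgue measure of $X$, and $\pm I:=I\cup(-I)$ for $I\subset\T$.

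\item If $\tau>\tau(\alpha)$, then for all small $\ell>0$:
\begin{enumerate}
\item[(D1)] $\norm{n\alpha}_\T>\ell$ whenever $0<|n|<\ell^{-1/\tau}$;
\item[(D2)] any $\lfloor\ell^{-\tau}\rfloor$ consecutive points of an orbit of the rotation meet every interval of length $\ell$.
\end{enumerate}
For (D2) use the first continued fraction denominator of $\alpha$ exceeding $3/\ell$.

\item For an interval $\Lambda\subset\Z$, let $H_{x,\Lambda}$ be the restriction of $H_x$ to $\Lambda$, and put $P_\Lambda(z):=\det(z-H_{x,\Lambda})$, $P_\emptyset:=1$ and $G_\Lambda:=(H_{x,\Lambda}-z)^{-1}$. By Cramer's rule,
\begin{equation}\label{cramer}
 |G_{[a,b]}(i,j)|=\frac{|P_{[a,i-1]}\,P_{[j+1,b]}|}{|P_{[a,b]}|},\qquad a\le i\le j\le b .
\end{equation}
\end{itemize}

\subsection{Schr\"odinger cocycles}
We refer to~\cite{Da} for background. For $z\in\C$ let
\[
 A^z(x):=\begin{pmatrix}z-V(x)&-1\\1&0\end{pmatrix},\qquad
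 A^z_n(x):=A^z(x+(n-1)\alpha)\cdots A^z(x).
\]
Up to sign, the entries of $A^z_n(x+a\alpha)$ are determinants $P_\Lambda(z)$ with $\Lambda\subset[a,a+n-1]$. The Lyapunov exponent $L(z)=\inf_n\frac1n\int\log\norm{A^z_n}\,dx$ satisfies the Thouless formula
\begin{equation}\label{thouless}
 L(z)=\int\log|z-t|\,d\nu(t).
\end{equation}
Since the rotation is uniquely ergodic, Furman's theorem~\cite{Fu} gives
\begin{equation}\label{furman}
 \lim_{n\to\infty}\frac1n\log\sup_x\norm{A^E_n(x)}=L(E).
\end{equation}
Given $E$ and $\epsilon>0$, submultiplicativity and continuity then give $\norm{A_n^z(x)}\le Ce^{n(L(E)+\epsilon)}$ for all $n$, $x$ and all complex $z$ near $E$. By telescoping,
\begin{equation}\label{telescope}
 \norm{A^z_n(x)-A^E_n(x)}\le C\,n\,|z-E|\,e^{n(L(E)+\epsilon)} .
\end{equation}

\begin{theorem}[Klein]\label{klein}
Let $\alpha$ be strongly Diophantine.
\begin{enumerate}
\item[(a)] Let $V\in G^s$ with $s<2$, $E\in\operatorname{supp}\nu$ and $\epsilon>0$. There is $b>0$ such that for all large $n$,
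\[
 \bigl|\{x:\ |\tfrac1n\log\norm{A_n^E(x)}-L(E)|>\epsilon\}\bigr|\le e^{-n^b}.
\]
\item[(b)] Let $V=\lambda U$, where $U\in G^s$ has no flat points and $\lambda\ge\lambda_0(U,\alpha)$. Then $L\ge\frac14\log\lambda$ on $\R$, and on compact intervals $\ids$ has a modulus of continuity $C\exp(-c\,|\log t|^b)$ with $b,c>0$.
\end{enumerate}
\end{theorem}
\begin{proof}
See~\cite[Section 4]{Kl} for (a) and~\cite[Theorem 1.1]{Kl} for (b).
\end{proof}

\subsection{Gevrey jets}
Fix $\sigma\ge1$. For $h>0$ let $\B_h$ be the space of real formal power series $f=\sum_rf_r\zeta^r/r!$ with
\[
 \norm{f}_h:=\sum_{r\ge0}|f_r|\,h^r/(r!)^\sigma<\infty .
\]
Because $\binom ri\le\binom ri^\sigma$, this is a commutative Banach algebra with unit. The norm does not increase when $h$ decreases. By Cauchy's estimates, the Taylor series of a function which is holomorphic and bounded by $B$ on $|\zeta|\le2h$ has norm at most $2B$.

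We write $[f]_x$ for the Taylor series at $x$ of $f\in C^\infty(\T)$, and $\norm f_h:=\sup_x\norm{[f]_x}_h$. The functions for which this is finite also form a Banach algebra.

\section{Finite scale spectral measures}\label{sec:finite}
In this section we approximate the quantiles of $\mu_x$. Here and in Section~\ref{sec:phase} we assume the hypotheses of Theorem~\ref{thmB}, with $s$ an integer, and fix $c>0$.

Choose $\tau>\tau(\alpha)$ and an integer $p_0>\tau(2s+1)$. For $n\ge1$ put
\[
 N:=n^{p_0},\qquad\delta_n:=e^{-cn/20},
\]
and let $V_n$ be the Fourier truncation of $V$ at degree $n^{2s}$. Since $|\hat V(k)|\le C\exp(-|k|^{1/s}/C)$, we have $\norm{V-V_n}_\infty\le Ce^{-n^2/C}$.

\begin{lemma}\label{growth}
Assume $L(E)>c$. For all large $n$, all $x\in\T$, all real $E'$ with $|E'-E|\le\delta_n$ and all $y>0$, both intervals $\Lambda=[1,N]$ and $\Lambda=[-N,-1]$ satisfy
\[
 |P_\Lambda(E'+iy)|\ge\min\{1,y^2\}\,e^{cn}.
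\]
\end{lemma}
\begin{proof}
We have $\sup_x\norm{A_n^E(x)}\ge e^{nL(E)}$. By~\eqref{telescope} with $\epsilon=c/40$, also $\sup_x\norm{A_n^{E'}(x)}\ge\frac12e^{nL(E)}$. Replacing $V$ by $V_n$ changes $A_n^{E'}$ by at most $1$ and turns it into a trigonometric polynomial of degree at most $n^{2s+1}$. By Bernstein's inequality, $\norm{A_n^{E'}}\ge\frac15e^{nL(E)}$ on some interval of length $(2\pi n^{2s+1})^{-1}$.

By (D2) this interval contains a point $x+a\alpha$ with $[a,a+n-1]\subset\Lambda$. Hence $|P_{\Lambda'}(E')|\ge e^{cn}$ for some interval $\Lambda'\subset\Lambda$. As $P_{\Lambda'}$ has real roots, the same bound holds at $E'+iy$. Finally, by~\eqref{cramer}, removing a piece from one end of an interval multiplies $|P|$ by the modulus of an entry of the resolvent, which is at most $1/y$. Two such removals, at most, lead from $\Lambda$ to $\Lambda'$.
\end{proof}

Let $H_n(x)$ be the matrix $H_{x,[-N,N]}$ with $V$ replaced by $V_n$, and let $\mu_{n,x}$ be its spectral measure at the site $0$. Its eigenvalues $E_1(x)<\dots<E_{2N+1}(x)$ are simple. Write
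\[
 \mu_{n,x}=\sum_k\rho_k(x)\,\delta_{E_k(x)},\qquad F_k:=\rho_1+\dots+\rho_k,\qquad F_0:=0 .
\]
All these functions are real analytic. For $0<u<1$ define
\[
 Q(x,u):=\inf\{t:\ \mu_x((-\infty,t])\ge u\},
\]
and define $Q_n$ in the same way from $\mu_{n,x}$. These are Borel functions, and $\nu$ is the image under $Q$ of Lebesgue measure on $\T\times(0,1)$.

\begin{proposition}\label{quantile}
Assume $L(Q(x,u))>c$. If $n$ is large enough and $|F_k(x)-u|>3\delta_n$ for all $k$, then $|Q(x,u)-Q_n(x,u)|\le2\delta_n$.
\end{proposition}
\begin{proof}
Write $E=Q(x,u)$ and $\delta=\delta_n$. Let $g$ and $g_n$ be the Borel transforms of $\mu_x$ and $\mu_{n,x}$, and let $z=E'+iy$ with $|E'-E|\le\delta$. The resolvent identity gives
\[
 |g(z)-G_{[-N,N]}(0,0)|\le y^{-1}\bigl(|G_{[-N,N]}(N,0)|+|G_{[-N,N]}(-N,0)|\bigr)
\]
and $|G_{[-N,N]}(N,0)|\le y^{-1}|G_{[1,N]}(N,1)|=y^{-1}|P_{[1,N]}|^{-1}$, and likewise at $-N$. Passing from $V$ to $V_n$ costs $y^{-2}\norm{V-V_n}_\infty$. By Lemma~\ref{growth},
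\[
 |g(z)-g_n(z)|\le3\,y^{-2}\max\{1,y^{-2}\}\,\delta^{20}.
\]
Consider
\[
 \Phi(E',y):=\int\Bigl(\frac12+\frac1\pi\arctan\frac{E'-t}{y}\Bigr)\,d\mu_x(t)
\]
and the analogous function $\Phi_n$. Then $\partial_y\Phi=\pi^{-1}\operatorname{Re}g$, and $\Phi\to1/2$ as $y\to\infty$. Integrating over $y\ge\delta^2$ we get $|\Phi(E',\delta^2)-\Phi_n(E',\delta^2)|\le\delta$. Moreover,
\[
 \mu_x((-\infty,E'-\delta])-\delta\le\Phi(E',\delta^2)\le\mu_x((-\infty,E'+\delta))+\delta,
\]
and the same holds for $\mu_{n,x}$ and $\Phi_n$. Since $\mu_x((-\infty,E))\le u\le\mu_x((-\infty,E])$, the choices $E'=E\pm\delta$ give
\[
 \mu_{n,x}((-\infty,E+2\delta])\ge u-3\delta,\qquad\mu_{n,x}((-\infty,E-2\delta])\le u+3\delta .
\]
Both left-hand sides are among the numbers $F_k(x)$. So the first is larger than $u$ and the second is smaller than $u$.
\end{proof}

\section{Variation with respect to the phase}\label{sec:phase}
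We now show that around most points $Q_n(\cdot,u)$ is analytic on a disc of polynomial size. Put $B:=2+e^{2\pi}\sum_k|\hat V(k)|$ and $r_n:=n^{-p}$, where $p\ge2s$ is an integer.

\begin{definition}
A point $(x,u)$ is $n$-regular if
\begin{enumerate}
\item $|F_k(x')-u|>3\delta_n$ for all $k$ and all $x'$ with $|x'-x|\le r_n$;
\item every $E_k$ extends holomorphically to the disc $|z-x|<r_n$, and is bounded there by $B$.
\end{enumerate}
\end{definition}

At an $n$-regular point, $Q_n(\cdot,u)$ coincides on $(x-r_n,x+r_n)$ with a single function $E_k$, by the continuity of the $F_k$.

\begin{proposition}\label{regular}
There is $p=p(s,\alpha)$ such that almost every $(x,u)$ is $n$-regular for all large $n$.
\end{proposition}
\begin{proof}
Let $P(x,E):=\det(E-H_n(x))$, and let $R(x,E)$ be the minor obtained by deleting the site $0$. Then $\rho_k=R/\partial_EP$ at $E=E_k$. The resultants in $E$
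\[
 \Delta(x):=\prod_k\partial_EP(x,E_k),\qquad
 \Delta_t(x):=\prod_k(R-t\,\partial_EP)(x,E_k)=\Delta(x)\prod_k(\rho_k(x)-t)
\]
are trigonometric polynomials of degree at most $D:=(4N+1)(2N+1)n^{2s}$.

Since the eigenvalues are simple, $\Delta\not\equiv0$, and $\Delta$ has at most $2D$ zeros in $\C/\Z$. On a disc which avoids them the $E_k$ are holomorphic. They are bounded by $\norm{H_n(z)}\le B$ when $|\operatorname{Im}z|\le n^{-2s}$. Thus condition 2 fails on a set of measure at most $4Dr_n$.

By analyticity, $\Delta_t\not\equiv0$ for all but finitely many $t$. So $\rho_k$ takes almost every value in $[0,1]$ at most $2D$ times, whence $\int|\rho_k'|\le2D$ and $\int|F_k'|\le2D(2N+1)$. For fixed $x$, the set of $u$ violating condition 1 has measure at most
\[
 \sum_k\Bigl(6\delta_n+\int_{x-r_n}^{x+r_n}|F_k'|\Bigr).
\]
Its integral in $x$ is at most $(2N+2)\bigl(6\delta_n+4D(2N+1)r_n\bigr)$. For large $p$ both bounds are summable in $n$, and the Borel--Cantelli lemma applies.
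\end{proof}

\section{Upper bounds for the density of states}\label{sec:upper}
The next proposition is a pointwise version of the modulus of continuity in~\cite{Kl}. It needs positivity of the exponent at a single energy.

\begin{proposition}\label{modulus}
Let $L:=L(E)>0$. Assume that for some $b\in(0,1)$ the sets $X_n:=\{x:\norm{A_n^E(x)}<e^{0.9nL}\}$ satisfy $|X_n|\le e^{-n^b}$ for large $n$. Then for all small $\delta$,
\[
 \nu([E-\delta,E+\delta])\le\exp\bigl(-(\log\delta^{-1})^{b/2}\bigr).
\]
\end{proposition}
\begin{proof}
For $\operatorname{Im}z>0$ let $\psi$ be a solution of $H_x\psi=z\psi$ which is square summable at $+\infty$, with $\xi_z(x):=(\psi(0),\psi(-1))$ a unit vector. This vector spans the stable direction of the cocycle, so
\begin{equation}\label{stable}
 L(z)=-\int\log\norm{A^z(x)\,\xi_z(x)}\,dx .
\end{equation}
Also $\psi(k)=-G_{[0,\infty)}(k,0)\,\psi(-1)$ for $k\ge0$, whence $\norm{A_n^z\xi_z}\le2/\operatorname{Im}z$ for $n\ge1$.

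Let $z_n:=E+ie^{-nL/2}$ and $z\in\{z_n,z_{n+1}\}$. By~\eqref{telescope} with $\epsilon=L/10$, we have $\norm{A_n^E\xi_z}\le Cne^{0.6nL}$. If $x\notin X_n$, the line through $\xi_z(x)$ is therefore within $Cne^{-0.3nL}$ of the most contracted direction of $A_n^E(x)$. The integrand in~\eqref{stable} is a Lipschitz function of $z$ and of this line. Hence
\[
 |L(z_n)-L(z_{n+1})|\le C\bigl(ne^{-0.3nL}+|X_n|\bigr)\le Ce^{-n^b}.
\]
By~\eqref{thouless},
\[
 L(E+iy)-L(E)=\frac12\int\log\Bigl(1+\frac{y^2}{(t-E)^2}\Bigr)d\nu(t).
\]
This tends to $0$ with $y$ and is at least $\frac{\log2}{2}\,\nu([E-y,E+y])$. So the interval with center $E$ and radius $e^{-nL/2}$ has measure at most $C\sum_{m\ge n}e^{-m^b}$, which proves the claim.
\end{proof}

\section{The staircase}\label{sec:stair}
In this section we construct the prescribed eigenvalue and the set of phases where it will be attained.

Let $s>s_0(\alpha)$. Choose $\tau>\tau(\alpha)$ such that $\kappa:=2(\tau-1/\tau)$ satisfies $1+\tau(1+\kappa)^6<s$. Then choose $\gamma,\beta>0$ and an integer $d\ge1$ such that, with $\sigma:=1+1/d$,
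\begin{equation}\label{parameters}
 \sigma+1/\gamma<s,\qquad\gamma(1+\kappa)^2<\beta,\qquad\beta(1+\kappa)^4<1/\tau .
\end{equation}
The algebras $\B_h$ are taken with this $\sigma$. The construction depends on a large integer $m_0$. Constants $C$ do not depend on $m_0$, and $o(1)$ denotes a quantity which tends to $0$ as $m_0\to\infty$, uniformly in all points and indices.

\subsection{Intervals and ramps}
The only interval of generation $0$ is $[0,1/2]$, of length $\ell_0:=1/2$. Each interval of generation $k$ is divided into $m_k$ closed intervals of length $\ell_{k+1}$, its \emph{children}, separated by $m_k-1$ open \emph{gaps} of length $\ell_{k+1}^{1+\kappa}$. These children and gaps have generation $k+1$. The number $m_k$ determines $\ell_{k+1}$, and for $k\ge1$ we take $m_k:=\lceil\ell_k^{-\kappa}\rceil$. Then $\ell_1=o(1)$ and
\[
 \tfrac14\,\ell_k^{1+\kappa}\le\ell_{k+1}\le\ell_k^{1+\kappa},\qquad k\ge1 .
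\]
Set $N_0:=1$, and for $k\ge1$ and $j\ge0$,
\[
 N_k:=\ell_k^{-1/\tau},\quad T_k:=\ell_k^{-\tau},\quad a_k:=\exp(-\ell_k^{-\beta}),\quad
 h_j:=\ell_{j+5},\quad\eta_j:=\frac{2a_{j+3}}{\ell_{j+3}} .
\]
By~\eqref{parameters}, for large $m_0$ we have $N_k\ge k+1$, $\eta_{j+1}\le\eta_j/2$ and
\begin{equation}\label{sizes}
 \frac{a_{k+1}}{\ell_{k+1}}=o(1)\,a_k,\qquad
 \eta_j\le\exp(-2h_j^{-\gamma}),\qquad
 \sum_{k\ge0}\frac{\log(1/a_{k+4})}{N_k}<\infty .
\end{equation}

Define the ramp $S$ by $S=0$ on $(-\infty,0]$, $S=1$ on $[1,\infty)$ and
\[
 S(t):=\frac1{1+e^{\varphi(t)}},\qquad\varphi(t):=t^{-d}-(1-t)^{-d},\qquad0<t<1 .
\]
It is non-decreasing and $S(1-t)=1-S(t)$. Cauchy's estimates on discs of radius $\min\{t,1-t\}/C$ show that $S\in G^\sigma$.

Let $\Theta^{(k)}$ be the even function on $\T$ given on $[0,1/2]$ by
\[
 \Theta^{(k)}(x):=a_k\sum_{b}S\bigl((x-b)/\ell_k^{1+\kappa}\bigr),
\]
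where $b$ runs over the left endpoints of the gaps of generation $k$. It rises by $a_k$ across each of these gaps and is constant between them. The \emph{staircase} and its truncations are
\[
 \Theta:=\sum_{k\ge1}\Theta^{(k)},\qquad\Theta_j:=\sum_{k=1}^{j+3}\Theta^{(k)} .
\]
If $k\le j+3$, then $h_j/\ell_k^{1+\kappa}\le\ell_{j+5}/\ell_{j+4}=o(1)$. Therefore
\begin{equation}\label{stepnorm}
 \norm{[\Theta^{(k)}]_x-\Theta^{(k)}(x)}_{h_j}=o(1)\,a_k,\qquad
 0\le\Theta^{(k)}\le\frac{a_k}{\ell_k},\qquad\norm{\Theta^{(j+3)}}_{h_j}\le\eta_j .
\end{equation}

\subsection{Good intervals}
Parametrize each gap of generation $k$ affinely by $t\in(0,1)$. We \emph{mark} its two endpoints and the two points where $\varphi(t)=\pm\log(a_k/a_{k+1})$. The complex zeros of the small divisors approach the real axis near the last two points.

\begin{definition}
The interval $[0,1/2]$ is good. A child $J$ of a good interval $I$ of generation $j$ is good if:
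\begin{enumerate}
\item[(G1)] $J$ is not one of the first two or last two children of $I$;
\item[(G2)] $(J+n\alpha)\cap(-J)=\emptyset$ for $|n|<N_{j+1}$;
\item[(G3)] when $j\ge1$, $\operatorname{dist}(J+n\alpha,\pm b)>2\ell_{j+1}$ for all $|n|\le T_j$ and all marked points $b$ of the gaps adjacent to $I$ or to an ancestor of $I$.
\end{enumerate}
\end{definition}

Let $K_j$ be the union of the sets $\pm I$ over the good intervals of generation $j$, and let $K:=\bigcap_jK_j$.

\begin{lemma}\label{measure}
$|K|=1-o(1)$.
\end{lemma}
\begin{proof}
We estimate $|K_j\setminus K_{j+1}|$. The gaps account for at most $\ell_{j+1}^\kappa$, and (G1) for at most $4/m_j$. If $J$ violates (G2), every $x\in\pm J$ satisfies $\norm{2x+n\alpha}_\T\le2\ell_{j+1}$ for some $|n|<N_{j+1}$. This accounts for at most $12\,\ell_{j+1}^{1-1/\tau}$.

If $J$ satisfies (G1) but not (G3), it lies within $2\ell_{j+1}$ of a point $\pm b-n\alpha$ of $I$. There are at most $16j$ points $\pm b$. By (D1), each of them yields at most $2T_j/N_j+1\le3\ell_j^{-\kappa/2}$ points in $I$, and each of these excludes at most $6$ children. Since $m_j\ge\ell_j^{-\kappa}$, the proportion excluded is at most $288\,j\,\ell_j^{\kappa/2}$. The sum of all these bounds over $j$ is $o(1)$.
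\end{proof}

Let $K_{j+1}^+$ be the closed $\ell_{j+1}$-neighborhood of $K_{j+1}$. By (G1), $K_{j+1}^+\subset K_j$. So a point $x\in K_{j+1}^+$ determines good intervals $I_0\supset\dots\supset I_j$, where $I_k$ has generation $k$ and $x\in\pm I_k$. Again by (G1), if $x\in I_k$ then a whole gap of generation $k+1$ lies between $x$ and each endpoint of $I_k$.

\subsection{Small divisors}

\begin{proposition}\label{divisor}
Let $0\le k<j$, $x\in K_{j+1}^+$ and $|n|\le T_j$. If $y:=x+n\alpha$ lies in $\pm I_k$ but not in $\pm I_{k+1}$, then $[\Theta_j]_y-[\Theta_j]_x$ is invertible in $\B_{h_j}$, and its inverse has norm at most $10/a_{k+2}$.
\end{proposition}
\begin{proof}
The series $[\Theta^{(i)}]_y$ is constant for $i\le k$, and so is $[\Theta^{(i)}]_x$ for $i\le k+1$. By~\eqref{stepnorm} and~\eqref{sizes}, our series differs by $o(1)\,a_{k+2}$ in norm from
\[
 f:=\Theta_j(y)-\Theta_j(x)+\bigl([\Theta^{(k+1)}]_y-\Theta^{(k+1)}(y)\bigr).
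\]
By the Neumann series it suffices to prove $\norm{f^{-1}}_{h_j}\le5/a_{k+2}$. Changing the sign of $x$ does not affect $f$, and changing that of $y$ replaces $\zeta$ by $-\zeta$. So we may assume $x\in I_{k+1}$ and $y\in I_k\setminus I_{k+1}$. By (G3), $y$ is at distance at least $\ell_{j+1}$ from the marked points of the two gaps adjacent to $I_{k+1}$.

If $y$ lies in neither of these gaps, one of them separates it from $x$. Then $|\Theta_j(y)-\Theta_j(x)|\ge a_{k+1}$, and $\norm{f^{-1}}_{h_j}\le2/a_{k+1}$ by~\eqref{stepnorm}.

Otherwise, by the symmetry of $S$, we may assume that $y$ lies in the right gap, with parameter $t_0$. Let $l:=\ell_{k+1}^{1+\kappa}$ and let $b$ be the right endpoint of $I_{k+1}$. Then $f$ is the Taylor series of
\[
 a_{k+1}\bigl(S(t_0+\zeta/l)+\theta\bigr),\qquad\theta:=\frac{\Theta_j(b)-\Theta_j(x)}{a_{k+1}} .
\]
Only generations $\ge k+2$ contribute to $\theta$, and at least one whole gap of generation $k+2$ does. Hence $a_{k+2}\le a_{k+1}\theta\le2a_{k+2}/\ell_{k+2}$. With $\Lambda:=\log(1+1/\theta)$ and $\Lambda_0:=\log(a_{k+1}/a_{k+2})$ this gives
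\begin{equation}\label{level}
 |\Lambda-\Lambda_0|\le\log(2/\ell_{k+2})\le\log(2/\ell_{j+1}).
\end{equation}
We use the identity
\[
 \frac1{S+\theta}=\frac1\theta\Bigl(1-\frac1{1+\theta}\cdot\frac1{1+e^{\varphi-\Lambda}}\Bigr).
\]
By Cauchy's estimates the required bound follows once we show that
\begin{equation}\label{nozero}
 |1+e^{\varphi(z)-\Lambda}|\ge1/2\qquad\text{for }|z-t_0|\le2h_j/l .
\end{equation}

Let $\omega:=\min\{t_0,1-t_0\}\ge\ell_{j+1}/l$. On the disc $|z-t_0|\le\omega/2$ we have $|\varphi'|\le C\omega^{-d-1}$, and on its real diameter $|\varphi'|\ge C^{-1}\omega^{-d-1}$. Thus on the disc in~\eqref{nozero},
\[
 |\varphi(z)-\varphi(t_0)|\le\Omega:=2C\omega^{-d-1}h_j/l .
\]
If $\Omega\le1$, then $|\operatorname{Im}\varphi|\le1$ there, so $e^{\varphi-\Lambda}$ has positive real part and~\eqref{nozero} holds.

Suppose $\Omega>1$. The function $\varphi$ is monotone on $(0,1)$, and the marked point where it equals $\Lambda_0$ is at distance at least $\ell_{j+1}/l$ from $t_0$. Hence
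\[
 |\varphi(t_0)-\Lambda_0|\ge\frac{\omega^{-d-1}\ell_{j+1}}{2C\,l}
 =\frac{\ell_{j+1}}{4C^2h_j}\,\Omega\ge\frac{\ell_{j+1}^{-\kappa}}{4C^2}\,\Omega
 \ge\Omega+1+\log\frac2{\ell_{j+1}}
\]
for large $m_0$. By~\eqref{level}, $|\operatorname{Re}\varphi(z)-\Lambda|\ge1$ on the disc, and~\eqref{nozero} holds again.
\end{proof}

\section{Correcting the potential}\label{sec:correct}
Here we find a potential for which $\lambda\Theta(x)$ is an eigenvalue at every phase $x\in K$. We use the notation of Appendix~\ref{app:tri}.

Put $w:=1/\lambda$ and $B_k:=20/a_{k+2}$. The integer $m_0$ is fixed first. By the last item of~\eqref{sizes}, for all large $\lambda$ condition~\eqref{hopping} of the appendix holds, and
\begin{equation}\label{tunnel}
 w^{N_{k-1}}\le\eta_k/10,\qquad k\ge1 .
\end{equation}

For $x\in K_{j+1}^+$ let $n_-<0<n_+$ be the times closest to $0$ at which $x+n\alpha\in\pm I_j$. For $j=0$ they are $\pm1$. For $j\ge1$ we have $|n_\pm|\le T_j$ by (D2). Since the endpoints of $I_j$ are marked, (G3) shows that $n_\pm$ are locally constant on $K_{j+1}^+$. Define
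\[
 R_k:=\{n\in[n_-,n_+]:\ x+n\alpha\in\pm I_k\},\qquad0\le k\le j .
\]
Then $R_0$ is the whole interval and $R_j=\{n_-,0,n_+\}$. By (D1) and (G2), distinct points of $R_k$ are at distance at least $N_k$.

Given $U$ with $\norm U_{h_j}<\infty$, let $M_j(x,U)$ be the tridiagonal matrix over $\B_{h_j}$, indexed by $R_0$, with off-diagonal entries $w$ and diagonal entries
\[
 v(n):=[U]_{x+n\alpha}-[\Theta_j]_x .
\]

\begin{proposition}\label{induction}
There are functions $W_1,W_2,\dots$ with $\norm{W_j}_{h_j}\le\eta_j$ such that $U_j:=\Theta_j+W_1+\dots+W_j$ has the following property. For all $j\ge0$ and $x\in K_{j+1}$, the matrix $M_j(x,U_j)$ is $j$-controlled and satisfies $D_j(0)=0$.
\end{proposition}
\begin{proof}
For $j=0$ there is no control condition, and $D_0(0)=v(0)=0$. Let $j\ge1$ and assume the statement for all smaller indices. All norms below are taken at $h_j$. The bounds from earlier stages remain valid, because $h_j$ decreases with $j$. For $\norm W\le\eta_j$ put
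\[
 U^W:=U_{j-1}+\Theta^{(j+3)}+W .
\]

\emph{Step 1: $M_j(x,U^W)$ is $j$-controlled for every $x\in K_{j+1}^+$.} Assume it is $k$-controlled for some $k<j$. Take $r\in R_k\setminus R_{k+1}$ and set
\[
 y:=x+r\alpha,\qquad\Delta:=[\Theta_j]_y-[\Theta_j]_x .
\]
We claim that
\begin{equation}\label{effective}
 D_k(r)=(1+f)\,\Delta+f',\qquad\norm f\le1/100,\quad\norm{f'}\le8\eta_k .
\end{equation}
For $k=0$ this holds with $f=0$ and $f'=[U^W-\Theta_j]_y$.

Let $k\ge1$. Then $y\in\pm I_k\subset K_k$, and the good intervals determined by $y$ are the same $I_0,\dots,I_{k-1}$. After a translation by $r$, the matrix $M_{k-1}(y,U_{k-1})$ is thus indexed by the interval between the two neighbors of $r$ in $R_{k-1}$, and its diagonal is
\[
 v'(n)=[U_{k-1}]_{x+n\alpha}-[\Theta_{k-1}]_y .
\]
By the induction hypothesis it is $(k-1)$-controlled, with $D'_{k-1}(r)=0$. Moreover,
\[
 \norm{v(n)-v'(n)-\Delta}\le\norm{U^W-U_{k-1}}+\norm{\Theta_j-\Theta_{k-1}}\le3\sum_{i\ge k}\eta_i\le6\eta_k .
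\]
Lemma~\ref{compare} at level $k-1$ gives $\norm{D_{k-1}(r)-(1+f)\Delta}\le7\eta_k$ with $\norm f\le1/100$. By Lemma~\ref{decimation}(b) and~\eqref{tunnel}, $\norm{D_k(r)-D_{k-1}(r)}\le\eta_k$. This proves~\eqref{effective}.

Now $\norm{\Delta^{-1}}\le10/a_{k+2}$ by Proposition~\ref{divisor}, and $\eta_k=o(1)\,a_{k+2}$ by~\eqref{sizes}. Hence $\norm{D_k(r)^{-1}}\le B_k$, and the matrix is $(k+1)$-controlled.

\emph{Step 2: solving the equation.} For $x\in K_{j+1}^+$ let $\mathcal D^W(x)$ be the constant term of the element $D_j(0)$ attached to $M_j(x,U^W)$. Locally it is a fixed rational function of the numbers $U^W(x+n\alpha)-\Theta_j(x)$, whose denominator does not vanish by Step 1. So $\mathcal D^W$ is smooth in the interior of $K_{j+1}^+$, and $[\mathcal D^W]_x=D_j(0)$ there. By Lemma~\ref{compare} at level $j$,
\begin{equation}\label{lipschitz}
 \norm{[\mathcal D^W-W]_x-[\mathcal D^{W'}-W']_x}\le\tfrac1{100}\norm{W-W'} .
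\end{equation}
Next compare $M_j(x,U^0)$ with $M_{j-1}(x,U_{j-1})$ at level $j-1$ and site $0$, recalling that $x\in K_j$. The diagonals agree at $n=0$ and differ by at most $2\eta_j$ elsewhere. Lemmas~\ref{compare} and~\ref{decimation}(b) give
\begin{equation}\label{start}
 \norm{[\mathcal D^0]_x}\le\tfrac2{100}\,\eta_j+w^{N_{j-1}}\le\eta_j/4 .
\end{equation}

Let $\chi$ be the convolution of the indicator of the $\ell_{j+1}/2$-neighborhood of $K_{j+1}$ with the probability density $S'$, rescaled to $[0,\ell_{j+1}/4]$. Then $\chi=1$ near $K_{j+1}$, the support of $\chi$ lies in the interior of $K_{j+1}^+$, and $\norm\chi\le2$ because $h_j/\ell_{j+1}=o(1)$. By~\eqref{lipschitz} and~\eqref{start}, the map
\[
 W\longmapsto\chi\cdot(W-\mathcal D^W)
\]
is a contraction of the ball $\norm W\le\eta_j$ into itself. Its fixed point $W_j$ satisfies $\mathcal D^{W_j}=0$ near $K_{j+1}$. This completes the induction.
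\end{proof}

\section{Proof of the results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thmA}}
By Lemma~\ref{measure} we may take $m_0$ so large that $|K|>1-\varepsilon/2$. Let $U_j$ be given by Proposition~\ref{induction}. Since $\norm{U_j-U_{j-1}}_{h_j}\le2\eta_j$, \eqref{sizes} gives
\[
 \norm{(U_j-U_{j-1})^{(r)}}_\infty\le2\exp(-2h_j^{-\gamma})\,h_j^{-r}(r!)^\sigma
 \le2\exp(-h_j^{-\gamma})\,C^r(r!)^{\sigma+1/\gamma}.
\]
These bounds are summable in $j$, and $U_0=\Theta_0\in G^\sigma$. By~\eqref{parameters}, $U_j$ converges to some $U_\lambda\in G^s$, with Gevrey constant independent of $\lambda$. Let $V:=\lambda U_\lambda$ and $\Sigma:=\lambda\,\Theta(K)$.

The set $\Sigma$ is compact. On an interval of generation $k$ the oscillation of $\Theta$ is at most $2a_{k+1}/\ell_{k+1}\le a_k$. So $\Sigma$ is covered by at most $1/\ell_k$ intervals of length $\lambda\exp(-\ell_k^{-\beta})$, and it has Hausdorff dimension zero.

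Fix $x\in K$. Let $\psi_j$ be the sequence of constant terms of the vector $\psi^j_0$ attached to $M_j(x,U_j)$, extended by zero. Since $D_j(0)=0$,
\[
 \psi_j(n+1)+\psi_j(n-1)+\lambda U_j(x+n\alpha)\,\psi_j(n)=\lambda\Theta_j(x)\,\psi_j(n),\qquad|n|<N_j .
\]
By Lemma~\ref{decimation}(a), $\psi_j(0)=1$ and $|\psi_j(n)|\le\lambda^{-|n|/2}$. A pointwise limit along a subsequence is an eigenfunction $\psi$ of $H_x$, with eigenvalue $E=\lambda\Theta(x)$ and the same bounds. Consequently $\mu_x(\Sigma)\ge\norm\psi^{-2}\ge1-2/\lambda$, and for large $\lambda$,
\[
 \nu(\Sigma)\ge(1-2/\lambda)\,|K|>1-\varepsilon .
\]
Finally, $A_n^E(x)$ maps $(\psi(0),\psi(-1))$ to a vector of norm at most $2\lambda^{-(n-1)/2}$. Since it has determinant one, $\norm{A_n^E(x)}\ge\frac12\lambda^{(n-1)/2}$. By~\eqref{furman}, $L(E)\ge\frac12\log\lambda$.\qed

\subsection{Proof of Theorem~\ref{thmB}}
Fix $c>0$ and keep the notation of Sections~\ref{sec:finite} and~\ref{sec:phase}. Let $q:=p+p_0+4$, which does not depend on $c$. Let $\epsilon_n:=e^{-b'n}$, where $b'$ is given by Lemma~\ref{sard} for $b=c/20$. Denote by $Y_n$ the closed $\epsilon_n$-neighborhood of the set of eigenvalues of the matrices $H_n(i/(4n^p))$, $0\le i<4n^p$. For large $n$ it is a union of at most $n^{q-3}$ intervals of length $2\epsilon_n$. Put $Y:=\liminf Y_n$.

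For $0<u<1$ and $n_0\ge1$, let $X(u,n_0)$ be the set of $x$ such that, for all $n\ge n_0$, the point $(x,u)$ is $n$-regular and $|Q(x,u)-Q_n(x,u)|\le2\delta_n$. By Propositions~\ref{quantile} and~\ref{regular}, almost every $(x,u)$ with $L(Q(x,u))>c$ satisfies $x\in X(u,n_0)$ for some $n_0$.

Apply Lemma~\ref{sard} to $X(u,n_0)$, with $f=Q(\cdot,u)$ and $f_n=Q_n(\cdot,u)$. Every point of $\T$ is within $r_n/4$ of some $i/(4n^p)$, so $f(X_0)\subset Y$. Hence for every Lebesgue null Borel set $Z$, the set of $x\in X(u,n_0)$ with $Q(x,u)\in Z\setminus Y$ is null. By Fubini's theorem,
\[
 \nu\bigl((Z\setminus Y)\cap\{L>c\}\bigr)=0 .
\]
Thus the restriction of $\nu_{\rm sing}$ to $\{L>c\}$ is carried by $Y$.

Consider the points $E\in Y_n$ with $\nu([E-2\epsilon_n,E+2\epsilon_n])\le n^{1-q}$. Each interval of $Y_n$ which contains such a point has $\nu$-measure at most $n^{1-q}$. So these points form a set of $\nu$-measure at most $n^{-2}$. By the Borel--Cantelli lemma, $\nu$-almost every $E\in Y$ satisfies
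\[
 \nu([E-2\epsilon_n,E+2\epsilon_n])>n^{1-q}\qquad\text{for all large }n .
\]
Given a small $\delta$, the first $n$ with $2\epsilon_n\le\delta$ is at most $C\log\delta^{-1}$, and the stated bound follows. It remains to let $c\to0$ along a sequence.\qed

\subsection{Proof of Corollary~\ref{corA}}
Let $s<2$. By Theorem~\ref{klein}(a), Proposition~\ref{modulus} applies at every $E\in\operatorname{supp}\nu$ with $L(E)>0$. Its upper bound is incompatible with the lower bound in Theorem~\ref{thmB}, so $\nu_{\rm sing}(\{L>0\})=0$. For $s>2=s_0(\alpha)$, apply Theorem~\ref{thmA} and recall that $\nu$ has no atoms.\qed

\subsection{Proof of Corollary~\ref{corB}}
By Theorem~\ref{klein}(b), $L>0$ everywhere and the lower bound in Theorem~\ref{thmB} fails at every energy. Hence $\nu_{\rm sing}=0$.\qed

\section{Appendix: some facts on tridiagonal matrices}\label{app:tri}
This appendix records the usual elimination of non-resonant sites by Schur complements, for matrices with entries in a commutative Banach algebra $\B$ with unit.

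Let $R_0=[n_-,n_+]\cap\Z\supset R_1\supset\cdots$ be sets containing $n_\pm$. Assume that distinct points of $R_k$ are at distance at least $N_k\ge k+1$. Let $M$ be a tridiagonal matrix indexed by $R_0$, with diagonal entries $v(n)\in\B$ and off-diagonal entries equal to a number $w>0$. Let $B_k\ge1$ be numbers such that
\begin{equation}\label{hopping}
 w\le10^{-8},\qquad\sum_{k\ge0}\frac{\log(2B_k)}{N_k}\le\frac14\log\frac1w .
\end{equation}

Suppose that the restriction of $M$ to $R_0\setminus R_k$ is invertible. For $r\in R_k$ there is then a unique vector $\psi_r^k$ which equals $1$ at $r$, vanishes on $R_k\setminus\{r\}$, and satisfies $M\psi_r^k=0$ outside $R_k$. It is supported strictly between the neighbors of $r$ in $R_k$. The Schur complement of $M$ on $R_k$ is the symmetric tridiagonal matrix
\[
 M^{(k)}(r',r):=(M\psi_r^k)(r'),\qquad r,r'\in R_k .
\]
We write $D_k(r):=M^{(k)}(r,r)$.

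We say that $M$ is \emph{$k$-controlled} if $D_i(r)$ is invertible and $\norm{D_i(r)^{-1}}\le B_i$, for all $i<k$ and $r\in R_i\setminus R_{i+1}$. The next lemma shows that this makes sense inductively.

\begin{lemma}\label{decimation}
If $M$ is $k$-controlled, its restriction to $R_0\setminus R_k$ is invertible, and for $r\in R_k\setminus\{n_\pm\}$:
\begin{enumerate}
\item[(a)] $\sum_{n\ne r}\norm{\psi_r^k(n)}\,w^{-|n-r|/2}\le1/10$;
\item[(b)] $\norm{D_k(r)-D_{k-1}(r)}\le w^{N_{k-1}}$, if $k\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w_0:=w$ and $w_{i+1}:=w_i(2B_i)^{1/N_i}$, so that $w_i\le w^{3/4}$ by~\eqref{hopping}. We prove by induction on $i\le k$ that $M^{(i)}$ is defined and that $\norm{M^{(i)}(r,r')}\le w_i^{|r-r'|}$ for neighbors $r,r'$ in $R_i$. This is clear for $i=0$.

Let $r_0<\dots<r_{m+1}$ be consecutive points of $R_i$, of which only the first and the last lie in $R_{i+1}$. Put $t_l:=M^{(i)}(r_l,r_{l+1})$. Then
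\[
 2B_i\norm{t_l}\le w_{i+1}^{\,r_{l+1}-r_l}\le1 .
\]
Define $g_{m+1}:=0$ and $g_l:=(D_i(r_l)-t_l^2g_{l+1})^{-1}$ for $l=m,\dots,1$. By the Neumann series these inverses exist and $\norm{g_l}\le2B_i$. They are the inverses of the pivots in Gaussian elimination. So the block of $M^{(i)}$ on $\{r_1,\dots,r_m\}$ is invertible, and hence so is the restriction of $M$ to $R_0\setminus R_{i+1}$.

The solution of $M^{(i)}\phi=0$ on this block with $\phi(r_0)=1$ and $\phi(r_{m+1})=0$ is
\[
 \phi(r_l)=\prod_{l'=1}^{l}(-t_{l'-1}g_{l'}),\qquad\text{so that}\qquad\norm{\phi(r_l)}\le w_{i+1}^{\,r_l-r_0}.
\]
The new off-diagonal entry is $t_m\phi(r_m)$, and it obeys the required bound. The same construction applies to the left of $r_0$. The diagonal entry at $r_0$ changes by $t_0\phi(r_1)$ and by a similar term from the left. The total is at most $2w^{3N_i/2}\le w^{N_i}$, which gives (b).

Finally, $\psi_{r_0}^{i+1}=\sum_{r'}\phi(r')\,\psi_{r'}^i$, where $r'$ runs over $r_0$ and the two adjacent blocks. Hence the supremum over $r$ of $\sum_n\norm{\psi_r^i(n)}w^{-|n-r|/2}$ grows at this step by a factor of at most
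\[
 1+2\sum_{n\ge N_i}w^{n/4}\le1+4\cdot100^{-(i+1)} .
\]
The product of these factors is less than $11/10$, which gives (a).
\end{proof}

\begin{lemma}\label{compare}
Let $M$ and $M'$ be $k$-controlled matrices with the same $w$ and with diagonals $v$ and $v'$. Assume that $r$ has the same two neighbors $r_-<r<r_+$ in their sets $R_k$. Then there are $c_n\in\B$ with $c_r=1$ and $\sum_{n\ne r}\norm{c_n}\le1/100$ such that
\[
 D_k(r)-D_k'(r)=\sum_{r_-<n<r_+}c_n\,(v(n)-v'(n)) .
\]
\end{lemma}
\begin{proof}
Let $\psi$ and $\psi'$ be the two vectors $\psi_r^k$. For the bilinear pairing, $D_k(r)=\langle\psi',M\psi\rangle$ and $D_k'(r)=\langle M'\psi',\psi\rangle$. By symmetry the formula holds with $c_n=\psi(n)\psi'(n)$. The bound follows from Lemma~\ref{decimation}(a).
\end{proof}

\section{Appendix: limits of analytic functions}\label{app:sard}
We use the two-constants theorem in the following form. There is an absolute constant $\vartheta\in(0,1)$ such that, if $f$ is holomorphic in the unit disc, $|f|\le1$, and $|f|\le\eta\le1$ on a subset of $[-\frac12,\frac12]$ of measure at least $\frac12$, then
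\begin{equation}\label{twoconstants}
 |f(z)|\le\eta^{\vartheta}\qquad\text{for }|z|\le1/2 .
\end{equation}
Indeed, the subset may be taken compact. The Green potential of Lebesgue measure on it is bounded above on the disc, and below on $|z|\le\frac12$, by positive absolute constants. This bounds its harmonic measure from below.

\begin{lemma}\label{sard}
Let $r_n=n^{-p}$, $\delta_n=e^{-bn}$ and $b':=\vartheta^2b/4$. Let $X\subset\T$ and $f,f_n:\T\to\R$ be measurable. Assume that for all $x\in X$ and $n\ge n_0$, we have $|f(x)-f_n(x)|\le2\delta_n$, and $f_n$ extends from $(x-r_n,x+r_n)$ to a holomorphic function on $|z-x|<r_n$ bounded by $B\ge1$. Then, up to a null set, $X=X_0\cup X_1$, where:
\begin{enumerate}
\item if $x\in X_0$ and $n$ is large, then $|f_n(y)-f(x)|\le e^{-b'n}$ for $|y-x|\le r_n/4$;
\item $X_1\cap f^{-1}(Z)$ is null for every null set $Z$.
\end{enumerate}
\end{lemma}
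\begin{proof}
Let $x\in X$ be a density point of $X$. We have $|f_n-f_{n+1}|\le4\delta_n$ on $X$. For large $n$, \eqref{twoconstants} on the disc $|z-x|<r_{n+1}$ and Cauchy's estimate give
\[
 |f_n'(x)-f_{n+1}'(x)|\le C\delta_n^\vartheta/r_{n+1}.
\]
Hence $f_n'(x)$ converges to a limit $v(x)$, and $|f_n'(x)-v(x)|\le\delta_n^{\vartheta/2}$ for large $n$. If $y\in X$ and $r_{n+1}^3<|y-x|\le r_n^3$, Taylor's formula for $f_n$ gives
\[
 |f(y)-f(x)-v(x)(y-x)|\le4\delta_n+\delta_n^{\vartheta/2}|y-x|+Cr_n^{-2}|y-x|^2 .
\]
The right-hand side divided by $|y-x|$ tends to $0$ as $n\to\infty$. So $f$ has derivative $v(x)$ at $x$ along $X$.

Let $X_1$ be the set of these $x$ with $v(x)\ne0$. It is a countable union of sets on each of which $f$ is injective with a Lipschitz inverse. This proves item 2.

The set where $v=0$ is the union of the sets
\[
 X_{0,m}:=\{x:\ v(x)=0,\ |f_n'(x)|\le\delta_n^{\vartheta/2}\text{ for all }n\ge m\},\qquad m\ge n_0 .
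\]
Let $X_0$ be the set of points $x$ which, for some $m$, belong to $X_{0,m}$ and are density points of it. For such $x$ we have $|f_n'|\le2B/r_n$ on the disc $|z-x|<r_n/2$. Applying~\eqref{twoconstants} to $f_n'$ on this disc, we get $|f_n'|\le2B\,\delta_n^{\vartheta^2/2}/r_n$ on $|z-x|\le r_n/4$ for large $n$. Therefore, for $|y-x|\le r_n/4$,
\[
 |f_n(y)-f(x)|\le B\,\delta_n^{\vartheta^2/2}+2\delta_n\le e^{-b'n},
\]
which proves item 1.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} A.~Avila and D.~Damanik. Absolute continuity of the integrated density of states for the almost Mathieu operator with non-critical coupling. \emph{Invent. Math.} 172, 2008.
\bibitem{ADZ} A.~Avila, D.~Damanik and Z.~Zhang. Singular density of states measure for subshift and quasi-periodic Schr\"odinger operators. \emph{Comm. Math. Phys.} 330, 2014.
\bibitem{CGYZ} H.~Cheng, L.~Ge, J.~You and Q.~Zhou. Global rigidity for ultra-differentiable quasiperiodic cocycles and its spectral applications. arXiv:2101.11150.
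\bibitem{Cr} W.~Craig. Pure point spectrum for discrete almost periodic Schr\"odinger operators. \emph{Comm. Math. Phys.} 88, 1983.
\bibitem{CS} W.~Craig and B.~Simon. Subharmonicity of the Lyaponov index. \emph{Duke Math. J.} 50, 1983.
\bibitem{Da} D.~Damanik. Schr\"odinger operators with dynamically defined potentials. \emph{Ergodic Theory Dynam. Systems} 37, 2017.
\bibitem{DT} D.~Damanik and S.~Tcheremchantsev. Upper bounds in quantum dynamics. \emph{J. Amer. Math. Soc.} 20, 2007.
\bibitem{El} L.~H.~Eliasson. Discrete one-dimensional quasi-periodic Schr\"odinger operators with pure point spectrum. \emph{Acta Math.} 179, 1997.
\bibitem{FSW} J.~Fr\"ohlich, T.~Spencer and P.~Wittwer. Localization for a class of one dimensional quasi-periodic Schr\"odinger operators. \emph{Comm. Math. Phys.} 132, 1990.
\bibitem{Fu} A.~Furman. On the multiplicative ergodic theorem for uniquely ergodic systems. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33, 1997.
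\bibitem{GJZ} L.~Ge, S.~Jitomirskaya and X.~Zhao. Stability of the non-critical spectral properties I: arithmetic absolute continuity of the integrated density of states. arXiv:2204.11000.
\bibitem{GWYZ} L.~Ge, Y.~Wang, J.~You and X.~Zhao. Transition space for the continuity of the Lyapunov exponent of quasiperiodic Schr\"odinger cocycles. arXiv:2102.05175.
\bibitem{GS1} M.~Goldstein and W.~Schlag. H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions. \emph{Ann. of Math.} 154, 2001.
\bibitem{GS2} M.~Goldstein and W.~Schlag. Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues. \emph{Geom. Funct. Anal.} 18, 2008.
\bibitem{JM} S.~Jitomirskaya and R.~Mavi. Dynamical bounds for quasiperiodic Schr\"odinger operators with rough potentials. \emph{Int. Math. Res. Not.}, 2017.
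\bibitem{Kl} S.~Klein. Anderson localization for the discrete one-dimensional quasi-periodic Schr\"odinger operator with potential defined by a Gevrey-class function. \emph{J. Funct. Anal.} 218, 2005; arXiv:math-ph/0312073.
\bibitem{Ko} S.~Kotani. Generalized Floquet theory for stationary Schr\"odinger operators in one dimension. \emph{Chaos Solitons Fractals} 8, 1997.
\bibitem{LWYZ} X.~Li, Z.~Wang, J.~You and Q.~Zhou. Transfer operators, canonical center dynamics, and spectral applications for long-range operators. arXiv:2606.29154.
\bibitem{MY} S.~Marmi and J.-C.~Yoccoz. Some open problems related to small divisors. In \emph{Dynamical Systems and Small Divisors}, Lecture Notes in Math. 1784, Springer, 2002.
\bibitem{Po} J.~P\"oschel. Examples of discrete Schr\"odinger operators with pure point spectrum. \emph{Comm. Math. Phys.} 88, 1983.
\bibitem{Sup} \emph{Supercritical Anderson localization for Diophantine frequencies}. Preprint, arXiv:2612.25132.
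\bibitem{WXYZ} J.~Wang, X.~Xu, J.~You and Q.~Zhou. Absolute continuity of the integrated density of states in the localized regime. arXiv:2305.00457.
\bibitem{WY} Y.~Wang and J.~You. Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles. \emph{Duke Math. J.} 162, 2013.
\bibitem{XZ} J.~Xu and S.~Zhang. Energy discontinuity of the Lyapunov exponent for quasiperiodic Schr\"odinger operators with Gevrey potentials. arXiv:2610.32623.
\end{thebibliography}

\end{document}
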